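\documentclass[12pt,a4paper]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\ol}{\overline}
\newcommand{\lr}{\underline\rho}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\rel}{\mathrm{rel}}
\newcommand{\calS}{\mathcal S}
\newcommand{\calB}{\mathcal B}
\newcommand{\calE}{\mathcal E}
\newcommand{\calL}{\mathcal L}
\newcommand{\calN}{\mathcal N}
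\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}

\begin{document}

\title{Exponential convergence of entropy solutions\\ to classical solutions\\ for the damped compressible Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider bounded weak entropy solutions to the isentropic Euler equations with friction in the whole space. The initial data may be large, may contain vacuum, and need not have limits at infinity. We only require the averages of the density over large cubes to be bounded below. In one dimension, we show that every such solution converges exponentially fast, in the uniformly local $L^2$ norm, to a classical solution. In higher dimensions the same holds for a constant far field, and for general data it holds with a smooth flow that solves the equations up to an exponentially small force. In all cases the entropy production of shocks decays exponentially. We deduce convergence to the porous medium flow at the optimal rate $t^{-1/2}$. For direction-dependent far fields we obtain convergence to the similarity profile without flatness or decay assumptions.
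\end{abstract}

\section{Introduction}

A polytropic gas moving through a porous medium is governed by the Euler equations with linear friction,
\begin{equation}\label{eq:Euler}
\begin{aligned}
\rho_t+\dv m&=0,\\
m_t+\dv\Big(\frac{m\otimes m}{\rho}\Big)+\nabla p(\rho)+\alpha m&=0
\end{aligned}
\end{equation}
in $(0,\infty)\times\R^d$. The unknowns are the density $\rho\ge0$ and the momentum $m=\rho u$. We take $\alpha>0$ and $p(\rho)=k\rho^\gamma$ with $k>0$, $\gamma>1$. With $h=p/(\gamma-1)$, the mechanical energy and its flux are
\[
\eta=\tfrac12\rho|u|^2+h(\rho),\qquad q=m\big(\tfrac12|u|^2+h'(\rho)\big).
\]
A weak solution is admissible if
\begin{equation}\label{eq:mu}
\mu:=-\big(\eta_t+\dv q+\alpha\rho|u|^2\big)\ge0 .
\end{equation}
The measure $\mu$ is the energy lost in shocks or other singularities. For large times, inertia should become negligible, which leads to the porous medium equation and Darcy's law,
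\begin{equation}\label{eq:PME}
\alpha\ol\rho_t=\Delta p(\ol\rho),\qquad \alpha\ol m=-\nabla p(\ol\rho).
\end{equation}

This expectation has been studied in two largely separate theories. The first concerns smooth solutions and starts with Hsiao and Liu~\cite{HL92}. It provides optimal rates~\cite{Nis96,NWY00}, stability of strong diffusion waves~\cite{Zha01}, asymptotic expansions~\cite{HW22}, and multi-dimensional results near constant states~\cite{WY01,STW03}. Its assumptions prevent the formation of shocks. The second theory concerns entropy solutions, which exist for large data if $d=1$, see~\cite{DCL89,HP06}. It identifies the leading term of the asymptotics, either a diffusion wave~\cite{HP03,HP06,DP09} or a Barenblatt solution~\cite{HPW11,LX24}. Eiter and Schindler~\cite{ES25} recently combined the relative entropy method of~\cite{LT13} with parabolic scaling variables. They obtain algebraic convergence in the scaled variables when the similarity profile is sufficiently flat. They also treat direction-dependent far fields for $d\geq2$, under an additional decay hypothesis on the profile.

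In this article we show that the second theory reduces to the first: up to an exponentially small error, an entropy solution on the line \emph{is} a classical solution. Thus shocks, vacuum and a possible lack of uniqueness influence the asymptotics, to all algebraic orders, only by selecting that classical solution. No far-field state is prescribed. Exponential decay was known for discontinuities of perturbed Riemann solutions~\cite{HT95}, and for entropy solutions on a bounded interval~\cite{PZ08}, where the entire solution relaxes exponentially. We are not aware of such a result for general entropy solutions in the whole space, where the solution itself evolves on algebraic time scales and need not converge at all.

The proof has three parts. First we show that an entropy solution is almost constant on balls of radius $\delta\sqrt t$, in a norm that resolves the unit scale. For this we iterate the compactness argument of Marcati and Milani~\cite{MM90} over all intermediate scales, in the manner of Avellaneda and Lin~\cite{AL87}. For local energy methods without conditions at infinity, see also~\cite{GS01}.

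Secondly, we compare the solution not with a fixed profile but with a smooth Euler flow that is steered towards it by a feedback term. This device comes from data assimilation~\cite{AOT14}. It was combined with relative energy estimates for regular gas flows in pipes in~\cite{GGK24}. The feedback damps the long waves in the difference, and friction damps the short ones, as we see from a corrector in the spirit of~\cite{SK85}. Hence the difference, and with it the feedback, decays exponentially.

Thirdly, we remove the feedback by changing the initial value of the smooth flow. This resembles exponential tracking on inertial manifolds~\cite{FST89}, but here there is no spectral gap. We use instead a Carleman estimate with a concave weight in time, an idea related to the convexity methods of~\cite{AN67}. For waves of large amplitude, the variation of the coefficients is stronger than the gain from this weight. In one dimension we find a multiplier for which that variation has the right sign, for every background flow, because $\gamma>1$.

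Section~\ref{se:results} states the results. Section~\ref{se:relent} contains the relative entropy identity and the first part of the proof, and Section~\ref{se:smooth} the second. Convergence rates towards~\eqref{eq:PME} are derived in Section~\ref{se:rates}. In Section~\ref{se:exact} we remove the force, first in one and then in several dimensions.

\section{Convergence results}\label{se:results}

We work with the following class of solutions, where $u:=0$ on $\{\rho=0\}$.

\begin{definition}
Fix $M,L,\lr>0$. We write $U=(\rho,m)\in\calS$ if $U$ is a distributional solution to the Cauchy problem for~\eqref{eq:Euler} with data $(\rho_0,m_0)$, if $0\le\rho\le M$ and $|m|\le M\rho$ a.e., if \eqref{eq:mu} holds in $(0,\infty)\times\R^d$, and if
\begin{equation}\label{eq:mass}
L^{-d}\int_{x+[0,L]^d}\rho_0\ \ge\ \lr\qquad\text{for all }x\in\R^d .
\end{equation}
\end{definition}

Only the physical entropy is used. For $d=1$ and $1<\gamma<3$, solutions with such time-independent bounds exist for all data with bounded density and velocity~\cite{DCL89,HP06}. For $d\ge2$, admissible solutions can be highly non-unique~\cite{LXX16}. We always take the representative of $U$ that is weakly continuous in time, and we measure distances in the norm
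\[
\|g\|_\ul:=\sup_{x\in\R^d}\|g\|_{L^2(B_1(x))}.
\]
By a \emph{smooth flow} we mean a density $r$ and a velocity $v$ that are $C^1$ in time with values in $C^j_b(\R^d)$ for every $j$.

\begin{theorem}\label{thm:smooth}
There are $T,c,C_j>0$, depending only on $d,k,\gamma,\alpha,M,L,\lr$, with the following property. For every $U\in\calS$ there is a smooth flow $(r,v)$ on $[T,\infty)\times\R^d$ with $\lr/2\le r\le2M$ and
\begin{equation}\label{eq:forced}
r_t+\dv(rv)=0,\qquad v_t+v\cdot\nabla v+\nabla h'(r)+\alpha v=f,
\end{equation}
such that for all $t\ge T$ and $j\ge0$,
\begin{gather}
\|U(t)-(r,rv)(t)\|_\ul+\sup_x\mu\big((t,\infty)\times B_1(x)\big)+\|\nabla^jf(t)\|_\infty\le C_j\ee^{-ct},\label{eq:exp}\\
|\nabla^jr|+t^{1/2}|\nabla^jv|+t^{3/2}\big|\nabla^j\big(\alpha v+\nabla h'(r)\big)\big|\le C_jt^{-j/2}.\label{eq:parabolic}
\end{gather}
\end{theorem}

In particular, vacuum occupies an exponentially small part of each unit ball. To describe far fields, we use the relation
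\begin{equation}\label{eq:far}
\rho_0-\ol\rho_0=\dv G+g,\qquad G\in L^\infty(\R^d;\R^d),\quad g\in L^{q_0}(\R^d),\quad 1\le q_0<\infty .
\end{equation}
It allows for periodic perturbations of mean zero as well as for perturbations of finite relative energy. We set $\kappa:=\min\{\frac12,\frac d{2q_0}\}$, with $\kappa:=\frac12$ if $g=0$. Whenever \eqref{eq:far} is assumed, constants may also depend on $\ol\rho_0$, $G$, $g$ and $q_0$.

Our main result states that the force is not needed.

\begin{theorem}\label{thm:exact}
Let $U\in\calS$, and assume one of the following:
\begin{enumerate}[label=(\alph*)]
\item $d=1$, or
\item $d\ge2$, and \eqref{eq:far} holds with a constant $\ol\rho_0>0$.
\end{enumerate}
Then Theorem~\ref{thm:smooth} holds with $f\equiv0$. That is, $U$ converges exponentially fast to a classical solution of~\eqref{eq:Euler} on $[T,\infty)\times\R^d$.

Without these assumptions, there is $c'>0$ such that for every large $t_0$ some classical solution stays within distance $\ee^{-c't_0}$ of $U$, in $\|\cdot\|_\ul$, for $t_0\le t\le\ee^{c't_0}$.
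\end{theorem}

We next compare with the porous medium flow, in the original variables.

\begin{theorem}\label{thm:rates}
Let $U\in\calS$, and let $(\ol\rho,\ol m)$ be the solution to~\eqref{eq:PME} with a bounded datum $\ol\rho_0\ge0$ satisfying~\eqref{eq:far}. Then, for large $t$,
\begin{equation}\label{eq:rates}
\|\rho(t)-\ol\rho(t)\|_\ul+t^{1/2}\|m(t)-\ol m(t)\|_\ul\le Ct^{-\kappa}.
\end{equation}
In particular, \eqref{eq:rates} holds with $\kappa=\frac12$ for $\ol\rho_0=\rho_0$.
\end{theorem}

\begin{corollary}\label{cor:similar}
Let $\hat\rho$ be measurable, bounded and positively homogeneous of degree zero, with $\inf\hat\rho>0$. There is a smooth profile $\rho^*$ with $\frac1\alpha\Delta p(\rho^*)+\frac y2\cdot\nabla\rho^*=0$ such that every $U\in\calS$ satisfying \eqref{eq:far} with $\ol\rho_0=\hat\rho$ obeys \eqref{eq:rates} with $\ol\rho(t,x)=\rho^*(x/\sqrt t)$.
\end{corollary}

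Bounded data of finite energy relative to $(\hat\rho,0)$, as in~\cite{ES25}, correspond to $q_0=2$, and they satisfy \eqref{eq:mass} automatically.

\begin{remark}
The rate $t^{-1/2}$ is optimal. If $(\rho,u)$ is an entropy solution, so is $(\rho,u+\xi')(t,x-\xi)$ with $\xi(t)=(1-\ee^{-\alpha t})e_1$, and both have the same initial density. For Riemann data with a density jump across $x_1=0$, this translation changes $\ol\rho$ by an amount of order $t^{-1/2}$. So the two errors cannot both be $o(t^{-1/2})$.

Nor can the decay in \eqref{eq:exp} be faster than exponential in general. For $d\ge2$, the vortex sheet $\rho=1$, $u=\ee^{-\alpha t}\operatorname{sign}(x_2)e_1$ has distance at least $c\,\ee^{-3\alpha t/2}$ from every uniformly Lipschitz flow.
\end{remark}

\begin{remark}
We do not know whether Theorem~\ref{thm:smooth} holds with $f\equiv0$ for non-constant far fields in dimension $d\ge2$. Moreover, it matters that $U$ is a weak solution. For the energy-variational solutions of~\cite{ES25}, the energy defect need not decay in the original variables, since a constant state with a constant defect is such a solution.
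\end{remark}

\section{Relative entropy and large-scale continuity}\label{se:relent}

From now on $\alpha=1$, which is achieved by the substitution $(t,x)\mapsto(\alpha t,\alpha x)$. We set $I:=[\lr/2,2M]$ and $\langle x\rangle:=(1+|x|^2)^{1/2}$. Constants in $\lesssim$, $\simeq$ and $O(\cdot)$ may depend on the fixed parameters and on the order of differentiation.

\subsection{Preparatory results}

Fix a radial mollifier $\omega\in C_c^\infty(B_1)$ and put
\[
Jg:=\omega*g,\qquad \calB g:=\nabla\Delta^{-1}(g-Jg).
\]
Then $\dv\calB g=g-Jg$. By Newton's theorem, $\calB$ is the convolution with an integrable kernel supported in $\ol{B_1}$. The operators $\calB$, $\nabla\calB$ and $\calB\dv$ are bounded on $L^2$ by Plancherel's theorem. Since their kernels are compactly supported, they are also bounded on $L^2(w\dd x)$, uniformly over weights with $|\nabla w|\le w$.

We shall use three standard results.
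\begin{enumerate}[label=\textbf{(F\arabic*)}]
\item\label{F1} (Div-curl lemma~\cite{Mur78}.) Let $\sigma_j\rightharpoonup\sigma$ and $\pi_j\rightharpoonup\pi$ in $L^2_\loc$ of a space-time domain. If $\partial_t\sigma_j+\dv n_j=0$ with $n_j$ bounded in $L^2_\loc$, and if $\nabla\pi_j$ is precompact in $H^{-1}_\loc$, then $\sigma_j\pi_j\to\sigma\pi$ in distributions.
\item\label{F2} (\cite{Vaz07,DK07}.) For a bounded nonnegative datum, the porous medium equation has exactly one bounded nonnegative distributional solution. It lies between the essential bounds of the datum. Solutions with a common upper bound are equicontinuous away from $t=0$, and a positive lower bound yields interior bounds for all derivatives.
\item\label{F3} (\cite{Kat75,Maj84}.) Symmetric hyperbolic systems, also with smoothing nonlocal terms of order zero, are locally well posed in the uniformly local spaces $H^N_\ul$, $N>d/2+1$. A solution persists, with the regularity of its data, as long as it is bounded in $C^1$ and stays in a compact subset of the state space.
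\end{enumerate}

Let $(r,v)$ be a smooth flow with $r\in I$ and $|v|\le1$. We write
\[
\sigma:=\rho-r,\qquad n:=m-rv,\qquad D:=\rho|u-v|^2,
\]
and $h(\rho\,|\,r):=h(\rho)-h(r)-h'(r)\sigma$, with $p(\rho\,|\,r)$ defined likewise. The relative entropy and its flux are
\[
\eta_\rel=\tfrac12D+h(\rho\,|\,r),\qquad
q_\rel=\tfrac12Du+\rho(u-v)\big(h'(\rho)-h'(r)\big)+v\,h(\rho\,|\,r).
\]
The following identity is well known, compare~\cite{LT13,ES25}.

\begin{lemma}
Let $s:=r_t+\dv(rv)$ and $f:=v_t+v\cdot\nabla v+\nabla h'(r)+v$. Then
\begin{equation}\label{eq:relent}
\begin{aligned}
\partial_t\eta_\rel+\dv q_\rel+D+\mu
={}&-\nabla v:\rho(u-v)\otimes(u-v)-p(\rho\,|\,r)\dv v\\
&-h''(r)\sigma s-\rho(u-v)\cdot f .
\end{aligned}
\end{equation}
Moreover,
\begin{equation}\label{eq:equiv}
\begin{gathered}
h(\rho\,|\,r)\simeq p(\rho\,|\,r)\simeq\big(p(\rho)-p(r)\big)\sigma\simeq\sigma^2,\\
\eta_\rel\simeq\sigma^2+|n|^2,\qquad
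|q_\rel|\lesssim(D\eta_\rel)^{1/2}+|v|\eta_\rel .
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
We have $\eta_\rel=\eta-m\cdot v+\rho(\frac12|v|^2-h'(r))+p(r)$. To obtain \eqref{eq:relent}, add to the energy balance \eqref{eq:mu} the momentum equation multiplied by $-v$, the continuity equation multiplied by $\frac12|v|^2-h'(r)$, and the identity
\[
p(r)_t+\dv(p(r)v)=p'(r)s+\big(p(r)-rp'(r)\big)\dv v .
\]
For $\rho\ge r/2$, \eqref{eq:equiv} follows from Taylor's formula and $\rho(u-v)=n-\sigma v$. For $\rho<r/2$, it follows from $|\sigma|\simeq1$ and the boundedness of $u$.
\end{proof}

\subsection{Continuity on the parabolic scale}

Consider a cylinder $P_R=(t_0-R^2,t_0+R^2)\times B_R(x_0)$ with $1\le R^2\le t_0$. For $b\in I$, let $e(R,b)^2$ be the mean of $|U-(b,0)|^2$ over $P_R$. We test \eqref{eq:relent} for $(r,v)=(b,0)$ with the square of a cut-off function and absorb the flux by \eqref{eq:equiv}. This gives
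\begin{equation}\label{eq:Cacc}
\sup_{|t-t_0|<R^2/4}\int_{B_{R/2}(x_0)}|U(t)-(b,0)|^2+\iint_{P_{R/2}}\rho|u|^2\lesssim R^d\,e(R,b)^2 .
\end{equation}

We use this estimate in two blow-up arguments. Let $U_j\in\calS$, $R_j\to\infty$, $b_j\in I$ and $e_j>0$. Evaluate $U_j$ at $(t_j+R_j^2t,x_j+R_jx)$ and set
\[
\sigma_j=\frac{\rho_j-b_j}{e_j},\qquad \pi_j=\frac{p(\rho_j)-p(b_j)}{e_j},\qquad n_j=\frac{R_jm_j}{e_j},\qquad S_j=\frac{\rho_ju_j\otimes u_j}{e_j}.
\]
Then
\begin{equation}\label{eq:scaled}
\partial_t\sigma_j+\dv n_j=0,\qquad \nabla\pi_j=-n_j-\dv S_j-R_j^{-2}\partial_tn_j .
\end{equation}
Suppose that $(U_j-(b_j,0))/e_j$ is bounded in $L^2_\loc$ of some open set. By \eqref{eq:Cacc}, $n_j$ is then bounded in $L^2_\loc$, and $|S_j|\le M|n_j|/R_j$ tends to zero in $L^2_\loc$. Hence \ref{F1} applies along a subsequence.

\begin{lemma}\label{lem:excess}
There are $\vartheta\in(0,\frac14)$, $e_0>0$ and $R_0\ge2/\vartheta$ such that the following holds. If $R\ge R_0$, $b\in I$ and $e(R,b)\le e_0$, then there is $b'$ with
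\[
|b'-b|\lesssim e(R,b),\qquad e(\vartheta R,b')\le\tfrac12e(R,b).
\]
\end{lemma}

\begin{proof}
Fix $\vartheta$ and consider a sequence of counterexamples with $R_j\to\infty$, $b_j\to b$ and $e_j:=e(R_j,b_j)\to0$. Since $\pi_j-p'(b_j)\sigma_j=O(e_j\sigma_j^2)\to0$ in $L^1$, the weak limits satisfy $\pi=p'(b)\sigma$. By \eqref{eq:scaled}, $\sigma_t=p'(b)\Delta\sigma$ in the unit cylinder. As $\|\sigma\|_{L^2}\lesssim1$, the function $\sigma$ is smooth with universal interior bounds.

The functions $\hat\pi_j:=(p(b_j+e_j\sigma)-p(b_j))/e_j$ converge locally uniformly to $\pi$. By \eqref{eq:equiv} and \ref{F1},
\[
\iint\varphi\,|\sigma_j-\sigma|^2\lesssim\iint\varphi\,(\pi_j-\hat\pi_j)(\sigma_j-\sigma)\to0
\]
for every test function $\varphi\ge0$. Also $m_j/e_j=n_j/R_j\to0$ in $L^2_\loc$. With $b_j':=b_j+e_j\sigma(0,0)$ we get $\limsup e(\vartheta R_j,b_j')/e_j\le C\vartheta$, where $C$ does not depend on $\vartheta$. For $C\vartheta<\frac12$ this is a contradiction.
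\end{proof}

\begin{proposition}\label{prop:modulus}
For every $\varepsilon>0$ there are $\delta,T_\varepsilon>0$ with the following property. For all $U\in\calS$, $t\ge T_\varepsilon$ and $x_0\in\R^d$ there is $b\in[\lr,M]$ such that
\[
\|U(t)-(b,0)\|_{L^2(B_1(x))}\le\varepsilon\qquad\text{whenever }|x-x_0|\le\delta\sqrt t .
\]
\end{proposition}

\begin{proof}
Take any sequence as above with $t_j=0$, $b_j=M$ and $e_j=1$, and let $\rho_\infty$ be a weak limit of the rescaled densities. By \ref{F1}, $(p(\rho_j)-p(\rho_\infty))(\rho_j-\rho_\infty)\to0$ in distributions. As $p$ is strictly increasing, $U_j\to(\rho_\infty,0)$ in $L^2_\loc$.

Test the rescaled continuity equation with $\varphi\in C_c^\infty([0,\infty)\times\R^d)$ and the momentum equation with $\nabla\varphi$. This gives
\[
\iint\big(\rho_j\varphi_t+p(\rho_j)\Delta\varphi+\rho_ju_j\otimes u_j:\nabla^2\varphi\big)+\int\rho_j(0)\varphi(0)=O(R_j^{-1}).
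\]
So $\rho_\infty$ solves the porous medium equation, and by \eqref{eq:mass} its datum takes values in $[\lr,M]$. By \ref{F2}, so does $\rho_\infty$, and it has a universal Lipschitz bound for $t\ge\frac12$.

The sequence was arbitrary. Hence, for each $\delta\in(0,\frac14)$ and all $t\geq T(\delta)$, there is $b\in[\lr,M]$ with $e(2\delta\sqrt t,b)\lesssim\delta$ on the cylinder centered at $(t,x_0)$. Then $e(\delta\sqrt t,b)\lesssim\delta$ on the cylinder centered at $(t,x)$. For small $\delta$ we can iterate Lemma~\ref{lem:excess} until the radius $R$ lies in $[\vartheta R_0,R_0)$. The changes of the constant sum to $O(\delta)$, so it stays in $I$, and $e(R,b)\lesssim\delta$. Now \eqref{eq:Cacc} gives the claim.
\end{proof}

\section{Convergence towards a smooth flow}\label{se:smooth}

We construct $(r,v)$ from the system
\begin{equation}\label{eq:observer}
r_t+\dv(rv)=s,\qquad v_t+v\cdot\nabla v+\nabla h'(r)+v=0
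\end{equation}
with the feedback $s=J^2(\rho-r)$. Put $\theta=\frac{\gamma-1}2$ and $z=z(r)=\sqrt{p'(r)}/\theta$. For $W=(z,v)$, the system takes the symmetric form
\begin{equation}\label{eq:symmetric}
z_t+v\cdot\nabla z+\theta z\dv v=z'(r)s,\qquad v_t+v\cdot\nabla v+\theta z\nabla z+v=0 .
\end{equation}
The quantities that have to remain small are collected in $Y:=(v,\nabla v,\nabla z)$.

\subsection{Decay of the relative entropy}

\begin{lemma}\label{lem:sync}
There are $\kappa_0,c>0$ such that the following holds. Let $t_1$ be a Lebesgue point of $t\mapsto U(t)\in L^1_\loc$. Let $(r,v)$ be a smooth flow solving \eqref{eq:observer} on $[t_1,t_2]$ with $s=J^2\sigma$, $r\in I$ and $|Y|\le\kappa_0$. Then, for $t_1\le t\le t_2$,
\[
\|(\sigma,n)(t)\|_\ul^2+\sup_x\mu\big((t,t_2)\times B_1(x)\big)\lesssim\ee^{-2c(t-t_1)}\|(\sigma,n)(t_1)\|_\ul^2 .
\]
\end{lemma}

\begin{proof}
Let $w=\ee^{-\kappa_0\langle x-x_0\rangle}$, and let $\|\cdot\|$ be the norm of $L^2(w\dd x)$. The operator $J$ is symmetric, and $|\nabla(wh''(r))|\lesssim\kappa_0w$. Therefore
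\[
\int wh''(r)\sigma J^2\sigma=\int J\big(wh''(r)\sigma\big)J\sigma\ge c\|J\sigma\|^2-C\kappa_0\|\sigma\|^2 .
\]
With \eqref{eq:relent} and \eqref{eq:equiv} we obtain, as distributions in time,
\begin{equation}\label{eq:sync1}
\ddt\int w\eta_\rel+\|\sqrt D\|^2+c\|J\sigma\|^2+\int w\dd\mu\le C\kappa_0\int w\eta_\rel .
\end{equation}

It remains to recover the short waves of $\sigma$. The differences satisfy
\[
\sigma_t+\dv n=-s,\qquad n_t+\nabla\big(p(\rho)-p(r)\big)+\dv S=-n-sv,
\]
where $S=\rho u\otimes u-rv\otimes v$. Since $u$ is bounded, $|n|+|S|\lesssim\sqrt D+\kappa_0|\sigma|$. In the weighted spaces, $n$ and $\calB\sigma_t$ are bounded in $L^2$, $\calB\sigma$ in $H^1$, and $n_t$ in $H^{-1}$. So the product rule applies and yields
\begin{align*}
\ddt\int wn\cdot\calB\sigma
={}&\int\big(p(\rho)-p(r)\big)\big(w(\sigma-J\sigma)+\nabla w\cdot\calB\sigma\big)+\int S:\nabla(w\calB\sigma)\\
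&-\int w(n+sv)\cdot\calB\sigma-\int wn\cdot\calB(\dv n+s).
\end{align*}
By \eqref{eq:equiv}, the bounds for $\calB$ and Young's inequality, for small $\kappa_0$ we have
\begin{equation}\label{eq:sync2}
\ddt\int wn\cdot\calB\sigma\ge c\|\sigma\|^2-C\big(\|\sqrt D\|^2+\|J\sigma\|^2\big).
\end{equation}
Let $H=\int w(\eta_\rel-\varepsilon_1n\cdot\calB\sigma)$. Choose first $\varepsilon_1$ and then $\kappa_0$ small. Then $H\simeq\|(\sigma,n)\|^2$, and \eqref{eq:sync1}, \eqref{eq:sync2} give
\[
H'+2cH+\int w\dd\mu\le0 .
\]
We integrate and take the supremum over $x_0$. Weak lower semicontinuity extends the estimate from almost all to all $t$.
\end{proof}

\subsection{Estimates for the derivatives}

Fix an integer $N>d/2+2$. For $R\ge1$ we now let $w=\ee^{-\langle(x-x_0)/R\rangle}$ and $\|g\|^2=R^{-d}\int w|g|^2$, and we define
\[
\calN_R(t):=\sup_{x_0}R^{2N}\big(\|\nabla^NW(t)\|^2+\|\nabla^{N+1}W(t)\|^2\big).
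\]
Clearly $\calN_{2R}\lesssim\calN_R$. For bounded $W$, Sobolev's inequality on cubes of side $R$ gives
\begin{equation}\label{eq:Sobolev}
|\nabla^jW|\lesssim R^{-j}\big(1+\calN_R^{1/2}\big)\qquad\text{for }j<N-d/2 .
\end{equation}

\begin{lemma}\label{lem:energy}
There are $R_N,K_N\geq1$ such that the following holds for $R\ge R_N$. If a smooth flow solves \eqref{eq:observer} on $[t_1,t_2]$ with $r\in I$, $|Y|\le1/R$ and $\|s\|_{C^{N+1}}\le R^{-N-2}$, then
\[
\calN_R(t)\le K_N\big(\ee^{-(t-t_1)/R^2}\calN_R(t_1)+1\big)\qquad\text{for }t_1\le t\le t_2 .
\]
\end{lemma}

\begin{proof}
Let $y=\|\nabla^NY\|$ and $\zeta=\|\nabla^Nz\|$. Summing the Gagliardo--Nirenberg inequalities over cubes of side $R$, we find
\begin{align}
\big\||\nabla^iY|\,|\nabla^{N-i}Y|\big\|&\lesssim e_1:=R^{-1}(y+R^{-N-1})&&(0\le i\le N),\notag\\
\big\||\nabla^iz|\,|\nabla^{N+1-i}z|\big\|&\lesssim e_2:=R^{-1}(\zeta+R^{-N})&&(1\le i\le N),\notag\\
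R^{-2}\zeta^2&\le\varepsilon y^2+C_\varepsilon R^{-2N-2}&&(\varepsilon>0).\label{eq:interp}
\end{align}
The derivatives of $z'(r)s$ up to order $N+1$ have norm $\lesssim R^{-N-2}(1+y)\le e_1$. Hence, for a derivative $\partial$ of order $N$,
\begin{equation}\label{eq:levelN}
\partial z_t+\theta z\dv\partial v=O(e_1),\qquad \partial v_t+\theta z\nabla\partial z+\partial v=O(e_1+e_2)
\end{equation}
in the norm $\|\cdot\|$. For derivatives of order $N+1$ we keep the terms $v\cdot\nabla\partial W$ on the left, and both right-hand sides are $O(e_1)$.

We multiply by $w\,\partial W$ and integrate by parts. Each derivative that falls on $w$, $z$ or $v$ gives a factor $O(1/R)$. With $y_v^2=\|\nabla^Nv\|^2+\|\nabla^{N+1}v\|^2$ we obtain
\[
\ddt\big(\|\nabla^NW\|^2+\|\nabla^{N+1}W\|^2\big)+2y_v^2\lesssim e_3:=e_1\zeta+(e_1+e_2)y .
\]
From \eqref{eq:levelN} and one integration by parts, summing over the derivatives of order $N$,
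\[
\ddt\sum_\partial R^{-d}\int w\,\partial v\cdot\nabla\partial z+c\|\nabla^{N+1}z\|^2\lesssim y_v^2+e_3 .
\]
Adding a small multiple of this to the previous inequality gives a functional $\calE\simeq y^2+\zeta^2$ with $\calE'+cy^2\lesssim e_3$. For large $R$, Young's inequality and \eqref{eq:interp} lead to
\[
\calE'+R^{-2}\calE\lesssim R^{-2N-2},
\]
and the claim follows.
\end{proof}

Combined with Proposition~\ref{prop:modulus}, this lemma allows us to double $R$ repeatedly.

\begin{proposition}\label{prop:decay}
Let $U\in\calS$, and let a smooth flow solve \eqref{eq:observer} on $[T,\infty)$ with $r\in I$ and $\sup_t\|W(t)\|_{C^2}<\infty$. Assume that $\|U-(r,rv)\|_\ul$ and all norms $\|s\|_{C^j}$ decay exponentially. Then \eqref{eq:parabolic} holds, and $\operatorname{dist}(r,[\lr,M])\to0$ uniformly as $t\to\infty$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:modulus} and interpolation with the $C^2$ bound, $\|Y(t)\|_\infty\to0$, and the last assertion holds. For the same reason, given $\varepsilon>0$ there is $\delta>0$ such that, for large $t$, the oscillation of $z(t)$ on balls of radius $\delta\sqrt t$ is at most $\varepsilon$.

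Fix $N$. For a large constant $\Lambda$, consider the statement
\begin{equation}\label{eq:induction}
|Y|\le1/R\quad\text{and}\quad\calN_R\le2K_N\qquad\text{for }t\ge\Lambda R^2 .
\end{equation}
Suppose that it holds for some large $R$. Then $|\nabla^2z|\lesssim R^{-2}$ by \eqref{eq:Sobolev}. If $\Lambda\ge\delta^{-2}$, interpolation with the oscillation bound gives $|\nabla z|\lesssim\sqrt\varepsilon/R$. By \eqref{eq:symmetric},
\[
(\partial_t+v\cdot\nabla+1)v=O(\sqrt\varepsilon/R),\qquad(\partial_t+v\cdot\nabla+1)\nabla v=O(R^{-2}).
\]
Integrating along trajectories, we get $|Y|\le1/(2R)$ for $t\ge2\Lambda R^2$, provided $\varepsilon$ is small and $R\ge R_*$. Here $\varepsilon$ and $R_*\geq R_N$ do not depend on $\Lambda$. For large $\Lambda$, the exponential decay of $s$ allows us to apply Lemma~\ref{lem:energy} with radius $2R$ and $t_1=2\Lambda R^2$. It gives
\[
\calN_{2R}\le K_N\big(CK_N\ee^{-\Lambda/2}+1\big)\le2K_N\qquad\text{for }t\ge4\Lambda R^2 .
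\]
So \eqref{eq:induction} passes from $R$ to $2R$. For $R=R_*$ and large $\Lambda$ it holds by $\|Y\|_\infty\to0$ and Lemma~\ref{lem:energy}.

As $N$ was arbitrary, \eqref{eq:Sobolev} yields $\nabla^jW=O(t^{-j/2})$ for all $j$. Then $\nabla^j(v_t+v)=O(t^{-(j+1)/2})$, so $\nabla^jv$ obeys the same bound, and $\nabla^jr_t=O(t^{-1-j/2})$. Finally,
\[
(\partial_t+1)\big(v+\nabla h'(r)\big)=\nabla h'(r)_t-v\cdot\nabla v,
\]
and the $j$-th derivatives of the right-hand side are $O(t^{-(j+3)/2})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Fix $N>d/2+2$ and $R\ge\max\{R_N,1/\kappa_0\}$. For small $\varepsilon>0$, choose a Lebesgue point $T$ in a unit interval beyond $\max\{T_\varepsilon,9\delta^{-2}\}$. By \ref{F3}, system \eqref{eq:observer} with $s=J^2(\rho-r)$ and $(r,v)(T)=(J^2\rho(T),0)$ has a local smooth solution. Proposition~\ref{prop:modulus} shows that $\|(\sigma,n)(T)\|_\ul$, $\operatorname{dist}(r(T),[\lr,M])$ and all derivatives of $r(T)$ are $O(\varepsilon)$.

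As long as $r\in I$ and $|Y|\le1/R$, Lemma~\ref{lem:sync} gives
\[
\|(\sigma,n)\|_\ul+\|s\|_{C^j}\lesssim\varepsilon\,\ee^{-c(t-T)} .
\]
For small $\varepsilon$, Lemma~\ref{lem:energy} and \eqref{eq:Sobolev} then bound $W$ in $C^2$, independently of $\varepsilon$. By Proposition~\ref{prop:modulus}, on each unit ball $W(t)$ is within $O(\varepsilon)$ in $L^2$ of a state $(z(b),0)$ with $b\in[\lr,M]$. By interpolation, its distance from that state in $C^1$ tends to zero with $\varepsilon$. For small $\varepsilon$, both conditions therefore hold with room to spare, and the solution is global. Proposition~\ref{prop:decay} gives \eqref{eq:parabolic}, and Lemma~\ref{lem:sync} gives the bound on $\mu$.

Finally, we replace $(r,v)$ by $\tilde r=r+\int_t^\infty s\dd t'$ and $\tilde v=rv/\tilde r$. This pair satisfies the continuity equation exactly. The change and its first time derivative are $O(\ee^{-ct})$ in every $C^j_b$. So \eqref{eq:forced}--\eqref{eq:parabolic} hold, and $\tilde r\in I$ after enlarging $T$.
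\end{proof}

\section{Convergence towards porous medium flows}\label{se:rates}

\begin{proof}[Proof of Theorem~\ref{thm:rates} and Corollary~\ref{cor:similar}]
By \eqref{eq:mass} and \eqref{eq:far}, all weak limits of $\ol\rho_0(x_j+R_j\,\cdot)$ with $R_j\to\infty$ are at least $\lr$. By rescaling and \ref{F2}, we may enlarge $T$ so that $\ol\rho\ge\lr/2$ and $\nabla^j\ol\rho=O(t^{-j/2})$ for $t\ge T$. With $(r,v)$ from Theorem~\ref{thm:smooth}, the difference $\zeta=r-\ol\rho$ satisfies
\begin{equation}\label{eq:difference}
\zeta_t=\Delta(A\zeta)-\dv F,\qquad A=\int_0^1p'(\ol\rho+\lambda\zeta)\dd\lambda,\qquad F=rv+\nabla p(r).
\end{equation}
Here $A\simeq1$, $\nabla^jA=O(t^{-j/2})$, $A_t=O(t^{-1})$ and $\nabla^jF=O(t^{-(j+3)/2})$.

We claim that $\zeta(T)=\dv G_1+g$ with $G_1\in L^\infty$. Indeed,
\[
\zeta_1:=\zeta(T)-(\rho_0-\ol\rho_0)=\dv\Big(\int_T^\infty(rv-m)\dd t-\int_0^Tm\dd t\Big)-\Delta\int_0^Tp(\ol\rho)\dd t,
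\]
and the integrals have finite $\|\cdot\|_\ul$ norm. So $J\zeta_1$ is the divergence of a bounded field, and so is $\zeta_1-J\zeta_1=\dv\calB\zeta_1$.

Fix $x_0$ and $t_0=R^2\ge2T$. Let $\varphi$ solve $\varphi_t+A\Delta\varphi=0$ backwards in time from the Dirac mass at $(t_0,x_0)$. Then
\begin{equation}\label{eq:duality}
\zeta(t_0,x_0)=\int\big(g\varphi-G_1\cdot\nabla\varphi\big)(T)+\int_T^{t_0}\!\!\int F\cdot\nabla\varphi .
\end{equation}
On $[t_0/2,t_0)$, the Gaussian bounds for $\varphi$, $\nabla\varphi$ and $\nabla^2\varphi$ from~\cite[Ch.~1]{Fri64} hold with constants independent of $t_0$, by scaling. In particular $\|\nabla\varphi(t)\|_{L^1}\lesssim(t_0-t)^{-1/2}$ there.

For $t\le t_0/2$, comparison with a multiple of the supersolution $\exp(C(t_0-t)/R^2-\langle(x-x_0)/R\rangle)$ gives $0\le\varphi\lesssim R^{-d}\ee^{-|x-x_0|/R}$. Moreover, $(\Delta\varphi)_t+\Delta(A\Delta\varphi)=0$, so by Kato's inequality $\|\Delta\varphi\|_{L^1}$ does not increase backwards in time. Hence $\|\Delta\varphi\|_{L^1}\lesssim R^{-2}$ and
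\[
\|\nabla\varphi\|_{L^1}\lesssim R^{-1}\|\varphi\|_{L^1}+R\|\Delta\varphi\|_{L^1}\lesssim R^{-1}.
\]
Now \eqref{eq:duality} gives $|\zeta(t_0,x_0)|\lesssim R^{-1}+\|g\|_{L^{q_0}}R^{-d/q_0}$. Interior estimates for \eqref{eq:difference} on cylinders of radius $R/2$ upgrade this to
\begin{equation}\label{eq:ratesj}
|\nabla^j(r-\ol\rho)|\lesssim t^{-\kappa-j/2}\qquad(j\ge0).
\end{equation}
Since $rv-\ol m=F-\nabla(A\zeta)$, estimate \eqref{eq:rates} follows from \eqref{eq:ratesj} and \eqref{eq:exp}.

If $\ol\rho_0=\hat\rho$ is homogeneous of degree zero, then $\ol\rho$ is smooth and, by uniqueness, self-similar. This proves the corollary with $\rho^*=\ol\rho(1,\cdot)$.
\end{proof}

\section{Convergence towards a classical solution}\label{se:exact}

Let $(r,v)$, $f$ and $c$ be as in Theorem~\ref{thm:smooth}. We look for a correction of size $\ee^{-\nu t}$ that cancels $f$. Throughout, we first choose $\nu\in(0,c)$ small and then enlarge $T$. In case (a) of Theorem~\ref{thm:exact} we set $\kappa=\frac12$.

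Let $\psi(t)=\nu t+t^{1-\kappa/2}/(1-\kappa/2)$, and define
\[
\ell=t^{-1-\kappa/2},\qquad\beta=1-2\psi',\qquad\lambda=\psi'-(\psi')^2-\psi'' .
\]
Then $\beta$ is as close to $1$, and $\lambda>0$ as small, as we wish. The concavity of $\psi$ gives
\begin{equation}\label{eq:lambda}
-\lambda'\ge\tfrac\kappa4\,\ell .
\end{equation}
To localize in space we use the weights $\chi=(t^2+|x-x_0|^2)^{-d-1}$. Their space-time derivatives of order $j$ are $O(t^{-j}\chi)$. They also satisfy
\begin{equation}\label{eq:Poincare}
\int\chi\zeta^2\lesssim\int\chi|\nabla\zeta|^2+\int\chi|J\zeta|^2 .
\end{equation}

\subsection{Arbitrary data in one dimension}

Let $X(t,y)$ be the flow map of $v$, parametrized by the mass coordinate $y$. Then $X_t=v$, and $\tau:=X_y=1/r$ is the specific volume. In this subsection $y$ is the spatial variable, also in $\chi$ and $J$. With the Lagrangian sound speed $a(\tau)=\sqrt{k\gamma}\,\tau^{-(\gamma+1)/2}$, system \eqref{eq:forced} becomes
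\begin{equation}\label{eq:Lagrange}
X_{tt}+X_t-a(X_y)^2X_{yy}=f .
\end{equation}
By \eqref{eq:exp} and \eqref{eq:parabolic},
\begin{equation}\label{eq:taubounds}
\partial_t^i\partial_y^j\tau=O(t^{-i-j/2})\quad(i\le2),\qquad\partial_y^jf=O(\ee^{-ct}).
\end{equation}
We write $a=a(\tau(t,y))$. Differentiating \eqref{eq:Lagrange} gives $\tau_t=(a^2\tau_y)_y+O(t^{-2})$. Since $aa''=\frac{\gamma+3}{\gamma+1}(a')^2$, this implies
\begin{equation}\label{eq:sign}
a_t-a^2a_{yy}=\frac{\gamma-1}{\gamma+1}\,aa_y^2+O(t^{-2}).
\end{equation}

Let $\mathcal K$ be the set of functions $V$ on $[T,\infty)\times\R$ with
\[
\|V(t)\|_{H^4_\ul}+\|V_t(t)\|_{H^3_\ul}\le\ee^{-\nu t}\qquad\text{for a.a. }t .
\]
For $\ol V\in\mathcal K$ define
\begin{gather*}
\calL V=V_{tt}+V_t-AV_{yy}-BV_y,\\
A=a(\tau+\ol V_y)^2,\qquad B=\tau_y\int_0^1(a^2)'(\tau+s\ol V_y)\dd s .
\end{gather*}
Then $X+V$ solves \eqref{eq:Lagrange} without force if and only if $\calL V=-f$ with $\ol V=V$. The formal adjoint is
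\[
\calL^*\varphi=\varphi_{tt}-\varphi_t-(A\varphi_y)_y-(E\varphi)_y,\qquad E=A_y-B .
\]
The functions $E$, $E_y$, $A-a^2$ and the first derivatives of $A-a^2$ are $O(\ee^{-\nu t})$.

\begin{lemma}[Carleman estimate]\label{lem:Carleman}
For $\varphi\in C_c^\infty([T,\infty)\times\R)$ we have, uniformly in $\ol V$, $x_0$ and large $T$,
\begin{equation}\label{eq:Carleman}
\iint\chi\ell\,\ee^{-2\psi}\varphi^2\lesssim\iint\chi\ell^{-1}\ee^{-2\psi}|\calL^*\varphi|^2+\int\big(\chi\ee^{-2\psi}|J\varphi|^2\big)(T).
\end{equation}
\end{lemma}

\begin{proof}
With $\varphi=\ee^\psi\zeta$ we have
\[
F:=\ee^{-\psi}\calL^*\varphi=\zeta_{tt}-\beta\zeta_t-(A\zeta_y)_y-\lambda\zeta-(E\zeta)_y .
\]
We use the multiplier $\mathcal M=-(g_0\zeta_t+g_1\zeta_y+g_2\zeta)$, where
\[
g_0=\frac\chi a,\qquad g_1=\chi a_y,\qquad g_2=\tfrac12(\partial_tg_0+\partial_yg_1)-\ell g_0 .
\]
Integration by parts gives
\[
\iint\big(F+(E\zeta)_y\big)\mathcal M=\int\mathcal Q(T)+\iint\mathcal R,
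\]
where
\begin{align*}
\mathcal Q={}&\tfrac12g_0(\zeta_t^2+A\zeta_y^2-\lambda\zeta^2)+g_1\zeta_t\zeta_y+g_2\zeta\zeta_t,\\
\mathcal R={}&\big((\beta-\ell)g_0+\partial_tg_0\big)\zeta_t^2+(\beta g_1-A\partial_yg_0+\partial_tg_1)\zeta_t\zeta_y\\
&+\big(\tfrac12g_0A_t+\tfrac12g_1A_y-A\partial_yg_1+\ell g_0A\big)\zeta_y^2-g_0\big(\tfrac12\lambda'+\lambda\ell\big)\zeta^2\\
&+(\beta g_2+\partial_tg_2)\zeta\zeta_t-A(\partial_yg_2)\zeta\zeta_y .
\end{align*}
By \eqref{eq:taubounds}, $g_2$ and $\partial_tg_2$ are $O(\chi t^{-1})$, and $\partial_yg_2=O(\chi t^{-3/2})$. The coefficient of $\zeta_t\zeta_y$ is $(1+\beta)\chi a_y+O(\chi t^{-1})$. By \eqref{eq:sign}, the coefficient of $\zeta_y^2$ equals, up to $O(\chi t^{-3/2})$,
\[
\chi\big(a_t+aa_y^2-a^2a_{yy}+a\ell\big)=\chi\Big(\frac{2\gamma}{\gamma+1}aa_y^2+a\ell\Big)+O(\chi t^{-2}).
\]
Setting $Z=aa_y\zeta_y$, we arrive at
\begin{align*}
\mathcal R={}&\frac\chi a\Big[\beta\zeta_t^2+(1+\beta)\zeta_tZ+\frac{2\gamma}{\gamma+1}Z^2\Big]+\chi a\ell\zeta_y^2-\frac\chi a\big(\tfrac12\lambda'+\lambda\ell\big)\zeta^2\\
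&+\chi\,O\Big(t^{-1}|\zeta_t|\big(|\zeta_t|+|\zeta_y|+|\zeta|\big)+t^{-3/2}(\zeta_y^2+\zeta^2)\Big).
\end{align*}
The product $(E\zeta)_y\mathcal M$ is bounded like the error term.

For $\beta=1$ the square bracket equals $(\zeta_t+Z)^2+\frac{\gamma-1}{\gamma+1}Z^2$. It is therefore positive definite for $\beta$ close to $1$. By \eqref{eq:lambda}, and since $\ell=t^{-5/4}$, the errors can be absorbed for large $T$:
\[
\mathcal R-(E\zeta)_y\mathcal M\gtrsim\chi\big(\zeta_t^2+\ell\zeta_y^2+\ell\zeta^2\big).
\]
At time $T$ we have $\mathcal Q\ge\chi\big(c_1\zeta_y^2-C(\lambda+T^{-1})\zeta^2\big)$ with $c_1>0$. As $\lambda$ is small, \eqref{eq:Poincare} gives $\int\mathcal Q(T)\ge-C\int\chi|J\zeta|^2(T)$. Since $|\mathcal M|\lesssim\chi(|\zeta_t|+|\zeta_y|+|\zeta|)$, Young's inequality yields \eqref{eq:Carleman}.
\end{proof}

The boundary term in \eqref{eq:Carleman} contains only $J\varphi$. By duality, this produces decaying solutions with smooth initial data, so that no derivatives are lost.

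\begin{lemma}\label{lem:linear}
For every $\ol V\in\mathcal K$ there is $V\in\mathcal K$ such that
\begin{equation}\label{eq:linear}
\calL V=-f,\qquad V(T)=0,\qquad V_t(T)=Jb\quad\text{for some $b$ with }\|b\|_\ul\le1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Theta^2=\int_T^\infty t^{2d+4}\ee^{2\psi-2ct}\dd t$, which tends to zero as $T\to\infty$. For $i\in\mathbb Z$, let $f_i$ be the restriction of $f$ to $y\in[i,i+1)$, and center $\chi$ at $i$. By the Cauchy--Schwarz inequality, $|\iint f_i\varphi|^2$ is at most $C\Theta^2$ times the right-hand side of \eqref{eq:Carleman}. The Hahn--Banach and Riesz theorems provide $V_i$ and $b_i$ with
\begin{gather*}
\iint V_i\,\calL^*\varphi-\int b_i\,J\varphi(T)=-\iint f_i\varphi\qquad\text{for all }\varphi,\\
\iint\chi^{-1}\ell\,\ee^{2\psi}V_i^2+\int\big(\chi^{-1}\ee^{2\psi}\big)(T)\,b_i^2\lesssim\Theta^2 .
\end{gather*}
We have $\chi^{1/2}\le\langle y-i\rangle^{-2}$ and $\ee^{2\nu t}\lesssim\ell\,\ee^{2\psi}$. So the sums $V=\sum V_i$ and $b=\sum b_i$ converge, and
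\begin{equation}\label{eq:lownorm}
\sup_{y_0}\int_T^\infty\ee^{2\nu t}\|V(t)\|_{L^2(B_1(y_0))}^2\dd t+\ee^{2\nu T}\|b\|_\ul^2\lesssim\Theta^2 .
\end{equation}
The function $V$ solves the Cauchy problem \eqref{eq:linear} by transposition. For smooth compactly supported sources, the adjoint problem has compactly supported $H^2$ solutions, so solutions by transposition are unique. Hence $V$ coincides with the usual solution, for which $(V,V_t)$ is locally bounded in time with values in $H^4_\ul\times H^3_\ul$.

It remains to improve \eqref{eq:lownorm}. Let $w=\ee^{-\kappa_1\langle y-y_0\rangle}$ with a small fixed $\kappa_1$, and take all norms with this weight. The coefficients $A_y$, $B$ and $A_t$ tend to zero as $T\to\infty$, in $H^2_\ul$, $H^3_\ul$ and $L^\infty$, respectively. For $j\le3$, the derivative $\phi=\partial_y^jV$ therefore satisfies
\[
\phi_{tt}+\phi_t-(A\phi_y)_y=-\partial_y^jf+R_j,\qquad\|R_j\|_{L^2}\le o(1)\|V\|_{H^4}.
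\]
Multiply by $w(2\phi_t+\phi)$. This produces the positive definite energy $\int w(\phi_t^2+A\phi_y^2+\phi\phi_t+\frac12\phi^2)$ and the dissipation $\int w(\phi_t^2+A\phi_y^2)$. The sum $\calE$ of these energies over $j\le3$ is equivalent to $\|V\|_{H^4}^2+\|V_t\|_{H^3}^2$, and
\begin{equation}\label{eq:damping}
\calE'+c_2\calE\lesssim\|V\|_{L^2}^2+\|f\|_{H^3}^2,
\end{equation}
where $c_2>0$ does not depend on $\nu$ or $T$. For $2\nu<c_2$, \eqref{eq:lownorm} and \eqref{eq:damping} give $\ee^{2\nu t}\calE(t)\lesssim\Theta^2$. Thus $V\in\mathcal K$ and $\|b\|_\ul\le1$ for large $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact} in case (a)]
The set $\mathcal K$ is convex, and compact for locally uniform convergence. Assign to $\ol V\in\mathcal K$ the set of all $V\in\mathcal K$ that satisfy \eqref{eq:linear}. This set is convex, and it is nonempty by Lemma~\ref{lem:linear}. The graph of the assignment is closed. Indeed, along a convergent sequence, $\ol V_y$, $V_y$, $V_{yy}$ and $V_t$ are uniformly Lipschitz, the last one by the equation, so they converge locally uniformly. The functions $b$ have a locally weakly convergent subsequence.

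By the Kakutani--Glicksberg theorem~\cite{Gli52}, a set-valued self-map of a nonempty compact convex subset of a locally convex Hausdorff space has a fixed point if its graph is closed and its values are nonempty and convex. Let $V$ be such a fixed point. Then $X+V$ is the flow map of a solution $(r^\sharp,v^\sharp)$ to \eqref{eq:forced} without force, given by
\[
r^\sharp(t,X+V)=(\tau+V_y)^{-1},\qquad v^\sharp(t,X+V)=X_t+V_t .
\]
This solution is bounded in $C^2$ in space and satisfies $|r^\sharp-r|+|v^\sharp-v|\lesssim\ee^{-\nu t}$. In particular $r^\sharp\in I$ for large $T$. All derivatives of its data at time $T$ are bounded, so it is a smooth flow by \ref{F3}. Thus \eqref{eq:exp} holds with $\nu$ in place of $c$, and Proposition~\ref{prop:decay} with $s=0$ gives \eqref{eq:parabolic}.
\end{proof}

\subsection{Extension to multiple dimensions}

For a constant far field, the coefficients decay slightly faster than the parabolic scaling dictates. This replaces the sign in \eqref{eq:sign}. On the other hand, we now have to control the vorticity.

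\begin{proof}[Proof of Theorem~\ref{thm:exact} in case (b)]
Let $W=(z(r),v)$. By \eqref{eq:ratesj} with constant $\ol\rho$, and by \eqref{eq:parabolic}, we have
\[
|\nabla z|+|v|\lesssim t^{-1/2-\kappa},\qquad|\nabla v|+|W_t|\lesssim t^{-1-\kappa},
\]
and the spatial derivatives of these quantities obey the same bounds. Fix $N>d/2+3$. Let $\mathcal K$ be the set of $V=(V_1,V_2)$ with values in $\R\times\R^d$ and $\|V\|_{H^N_\ul}+\|V_t\|_{H^{N-1}_\ul}\le\ee^{-\nu t}$. For $\ol V\in\mathcal K$ put $a=\theta(z+\ol V_1)$, $\mathsf D=\partial_t+(v+\ol V_2)\cdot\nabla$ and
\[
\calL V=\begin{pmatrix}\mathsf DV_1+a\dv V_2+V_2\cdot\nabla z+\theta V_1\dv v\\ \mathsf DV_2+a\nabla V_1+V_2+V_2\cdot\nabla v+\theta V_1\nabla z\end{pmatrix}.
\]
Then $W+V$ solves \eqref{eq:symmetric} with $s=0$ if $\calL V=-(0,f)$ and $\ol V=V$.

\emph{Reduction to a wave equation.} For a test function $\Phi=\ee^\psi Z$, $Z=(\zeta,\xi)$, let $F=-\ee^{-\psi}\calL^*\Phi$. Then
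\begin{equation}\label{eq:adjoint}
\begin{aligned}
\mathsf D\zeta+\psi'\zeta+a\dv\xi&=F_1+E_1Z,\\
\mathsf D\xi-(1-\psi')\xi+a\nabla\zeta&=F_2+E_2Z,
\end{aligned}
\end{equation}
where the matrices $E_i$ and their first derivatives are $O(t^{-1/2-\kappa})$. Write $|Z|_1=|Z|+|\nabla Z|$ and
\[
\pi:=\mathsf D\zeta-F_1=-\psi'\zeta-a\dv\xi+E_1Z .
\]
Applying $\mathsf D$ and using the divergence of the second equation in \eqref{eq:adjoint}, we obtain
\[
\mathsf D\pi=\beta\pi+\lambda\zeta+\dv(a^2\nabla\zeta)+O\big(|F|_1+t^{-1/2-\kappa}|Z|_1\big).
\]

\emph{Carleman estimate.} Let $Q=\pi^2+a^2|\nabla\zeta|^2-\lambda\zeta^2$ and
\[
e=|F|_1|Z|_1+t^{-1/2-\kappa}|\pi||Z|_1+t^{-1-\kappa}|Z|_1^2 .
\]
Then
\begin{align*}
\mathsf DQ&=2\beta\pi^2-\lambda'\zeta^2+2\dv(a^2\pi\nabla\zeta)+O(e),\\
\mathsf D(\zeta\pi)&=2\pi^2-Q+\beta\zeta\pi+\dv(a^2\zeta\nabla\zeta)+O\big(|F|_1|Z|_1+t^{-1/2}|Z|_1^2\big).
\end{align*}
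We multiply these identities by $\chi$ and by $\chi_t-\ell\chi=O(\chi/t)$, respectively. The terms $\chi_tQ$ cancel, and
\begin{equation}\label{eq:md1}
\ddt\int\big(\chi Q+(\chi_t-\ell\chi)\zeta\pi\big)=\int\chi\big(2\beta\pi^2-\lambda'\zeta^2+\ell Q+O(e)\big).
\end{equation}
By \eqref{eq:lambda}, the main terms on the right control $\int\chi(\pi^2+\ell|\zeta|_1^2)$. The second equation in \eqref{eq:adjoint} and its curl give
\begin{equation}\label{eq:md2}
\ddt\int\chi\ell\big(|\xi|^2+|\curl\xi|^2\big)\ge\int\chi\ell\big(|\xi|^2+|\curl\xi|^2\big)-C\int\chi\big(\ell|\nabla\zeta|^2+e\big).
\end{equation}
Moreover, $|\dv\xi|\lesssim|\pi|+|Z|$, and
\[
\int\chi|\nabla\xi|^2\lesssim\int\chi\big(|\dv\xi|^2+|\curl\xi|^2+|\xi|^2\big).
\]
We add a small multiple of \eqref{eq:md2} to \eqref{eq:md1} and integrate over $t\ge T$. Since $t^{-1-\kappa}=o(\ell)$, the error $e$ is absorbed up to $C\ell^{-1}|F|_1^2$. The boundary term from \eqref{eq:md2} has a good sign, and the one from \eqref{eq:md1} is treated with \eqref{eq:Poincare} as before. We arrive at
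\begin{equation}\label{eq:Carlemanmd}
\iint\chi\ell\,\ee^{-2\psi}|\Phi|^2\lesssim\iint\chi\ell^{-1}\ee^{-2\psi}|\calL^*\Phi|_1^2+\int\big(\chi\ee^{-2\psi}|J\Phi_1|^2\big)(T).
\end{equation}

\emph{Solvability.} We split $f$ over unit cubes and argue by duality as in Lemma~\ref{lem:linear}, using that $\langle i\rangle^{-d-1}$ is summable over $\mathbb Z^d$. This gives a solution to
\[
\calL V=-(0,f),\qquad V(T)=(Jb,0).
\]
Because of the gradient on the right of \eqref{eq:Carlemanmd}, it has the form $V=V^0+\dv V^1$, where $V^0$, $V^1$ and $b$ satisfy \eqref{eq:lownorm}. By uniqueness, $V$ is the usual $H^N_\ul$ solution.

With the fixed weight $w=\ee^{-\kappa_1\langle x-x_0\rangle}$ and a small $\varepsilon_1>0$, let
\[
\calE=\sum_{|j|\le N}\int w|\partial^jV|^2+\varepsilon_1\sum_{|j|<N}\int w\,\partial^jV_2\cdot\nabla\partial^jV_1 .
\]
As in Lemma~\ref{lem:energy}, the first sum dissipates $V_2$ in $H^N$, and the second dissipates $\nabla V_1$ in $H^{N-1}$. All commutators and lower-order terms contribute $o(1)\calE$, since $\nabla W$ and $\ol V$ tend to zero in $H^N_\ul$. So $\calE'+c_2\calE\lesssim\|V\|_{L^2}^2+\|f\|_{H^N}^2$. An integration by parts gives
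\[
\|V\|_{L^2}^2\lesssim\calE^{1/2}\big(\|V^0\|_{L^2}+\|V^1\|_{L^2}\big).
\]
For $4\nu<c_2$ we conclude $\ee^{2\nu t}\calE\lesssim\Theta^2$, and the equation bounds $V_t$. Hence $V\in\mathcal K$ for large $T$.

The Kakutani--Glicksberg theorem now gives a fixed point, exactly as in case (a). Then \ref{F3} and Proposition~\ref{prop:decay} show that $W+V$ has the asserted properties.
\end{proof}

\begin{proof}[Proof of the last assertion of Theorem~\ref{thm:exact}]
Let $t_1=\ee^{c't_0}$, and let $U^\sharp$ be the classical solution with data $(r,rv)(t_0)$ at time $t_0$. Fix $N$ and $R$ as in the proof of Theorem~\ref{thm:smooth}. As long as the density of $U^\sharp$ lies in $I$ and its quantities $Y$ are bounded by $1/R$, Lemma~\ref{lem:energy} bounds $U^\sharp$ in $C^2$.

We apply \eqref{eq:relent} to $U^\sharp$, with reference flow $(r,v)$ and weight $w=\ee^{-\langle(x-x_0)/\sqrt{t_1}\rangle}$. By \eqref{eq:equiv} and \eqref{eq:parabolic}, the function $H=\int w\eta_\rel$ satisfies
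\[
H'\le\frac CtH+Ct_1^{d/2}\ee^{-2ct}\quad(t_0\le t\le t_1),\qquad H(t_0)=0 .
\]
Hence $H\lesssim t_1^{C+d/2}\ee^{-2ct_0}\le\ee^{-ct_0}$ for small $c'$. By interpolation, $U^\sharp$ is exponentially close to $(r,rv)$ in $C^1$. For large $t_0$ the two conditions therefore persist, and $U^\sharp$ exists up to $t_1$. Together with \eqref{eq:exp} this proves the assertion.
\end{proof}

\footnotesize
\begin{thebibliography}{NWY00}

\bibitem[AN67]{AN67} S.~Agmon and L.~Nirenberg, \emph{Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space}, Comm. Pure Appl. Math. 20 (1967).

\bibitem[AL87]{AL87} M.~Avellaneda and F.-H.~Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. 40 (1987).

\bibitem[AOT14]{AOT14} A.~Azouani, E.~Olson, and E.~S.~Titi, \emph{Continuous data assimilation using general interpolant observables}, J. Nonlinear Sci. 24 (2014).

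\bibitem[DP09]{DP09} C.~M.~Dafermos and R.~Pan, \emph{Global BV solutions for the $p$-system with frictional damping}, SIAM J. Math. Anal. 41 (2009).

\bibitem[DK07]{DK07} P.~Daskalopoulos and C.~E.~Kenig, \emph{Degenerate Diffusions}, European Mathematical Society, 2007.

\bibitem[DCL89]{DCL89} X.~Ding, G.-Q.~Chen, and P.~Luo, \emph{Convergence of the fractional step Lax--Friedrichs scheme and Godunov scheme for the isentropic system of gas dynamics}, Comm. Math. Phys. 121 (1989).

\bibitem[ES25]{ES25} T.~Eiter and S.~Schindler, \emph{Time-asymptotic self-similarity of the damped compressible Euler equations in parabolic scaling variables}, arXiv:2507.03688.

\bibitem[FST89]{FST89} C.~Foias, G.~R.~Sell, and E.~S.~Titi, \emph{Exponential tracking and approximation of inertial manifolds for dissipative nonlinear equations}, J. Dynam. Differential Equations 1 (1989).

\bibitem[Fri64]{Fri64} A.~Friedman, \emph{Partial Differential Equations of Parabolic Type}, Prentice-Hall, 1964.

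\bibitem[GS01]{GS01} Th.~Gallay and S.~Slijep\v cevi\'c, \emph{Energy flow in formally gradient partial differential equations on unbounded domains}, J. Dynam. Differential Equations 13 (2001).

\bibitem[GGK24]{GGK24} J.~Giesselmann, M.~Gugat, and T.~Kunkel, \emph{Observer-based data assimilation for barotropic gas transport using distributed measurements}, Commun. Math. Sci. 22 (2024).

\bibitem[Gli52]{Gli52} I.~L.~Glicksberg, \emph{A further generalization of the Kakutani fixed point theorem, with application to Nash equilibrium points}, Proc. Amer. Math. Soc. 3 (1952).

\bibitem[HL92]{HL92} L.~Hsiao and T.-P.~Liu, \emph{Convergence to nonlinear diffusion waves for solutions of a system of hyperbolic conservation laws with damping}, Comm. Math. Phys. 143 (1992).

\bibitem[HT95]{HT95} L.~Hsiao and S.~Tang, \emph{Construction and qualitative behavior of the solution of the perturbated Riemann problem for the system of one-dimensional isentropic flow with damping}, J. Differential Equations 123 (1995).

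\bibitem[HP03]{HP03} F.~Huang and R.~Pan, \emph{Convergence rate for compressible Euler equations with damping and vacuum}, Arch. Ration. Mech. Anal. 166 (2003).

\bibitem[HP06]{HP06} F.~Huang and R.~Pan, \emph{Asymptotic behavior of the solutions to the damped compressible Euler equations with vacuum}, J. Differential Equations 220 (2006).

\bibitem[HPW11]{HPW11} F.~Huang, R.~Pan, and Z.~Wang, \emph{$L^1$ convergence to the Barenblatt solution for compressible Euler equations with damping}, Arch. Ration. Mech. Anal. 200 (2011).

\bibitem[HW22]{HW22} F.~Huang and X.~Wu, \emph{The time asymptotic expansion for the compressible Euler equations with damping}, arXiv:2210.13157.

\bibitem[Kat75]{Kat75} T.~Kato, \emph{The Cauchy problem for quasi-linear symmetric hyperbolic systems}, Arch. Ration. Mech. Anal. 58 (1975).

\bibitem[LT13]{LT13} C.~Lattanzio and A.~E.~Tzavaras, \emph{Relative entropy in diffusive relaxation}, SIAM J. Math. Anal. 45 (2013).

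\bibitem[LX24]{LX24} J.-R.~Luo and T.-J.~Xiao, \emph{Sharper $L^1$-convergence rates of weak entropy solutions to damped compressible Euler equations}, arXiv:2408.13691.

\bibitem[LXX16]{LXX16} T.~Luo, C.~Xie, and Z.~Xin, \emph{Non-uniqueness of admissible weak solutions to compressible Euler systems with source terms}, Adv. Math. 291 (2016).

\bibitem[Maj84]{Maj84} A.~Majda, \emph{Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables}, Springer, 1984.

\bibitem[MM90]{MM90} P.~Marcati and A.~Milani, \emph{The one-dimensional Darcy's law as the limit of a compressible Euler flow}, J. Differential Equations 84 (1990).

\bibitem[Mur78]{Mur78} F.~Murat, \emph{Compacit\'e par compensation}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 5 (1978).

\bibitem[Nis96]{Nis96} K.~Nishihara, \emph{Convergence rates to nonlinear diffusion waves for solutions of system of hyperbolic conservation laws with damping}, J. Differential Equations 131 (1996).

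\bibitem[NWY00]{NWY00} K.~Nishihara, W.~Wang, and T.~Yang, \emph{$L_p$-convergence rate to nonlinear diffusion waves for $p$-system with damping}, J. Differential Equations 161 (2000).

\bibitem[PZ08]{PZ08} R.~Pan and K.~Zhao, \emph{Initial boundary value problem for compressible Euler equations with damping}, Indiana Univ. Math. J. 57 (2008).

\bibitem[SK85]{SK85} Y.~Shizuta and S.~Kawashima, \emph{Systems of equations of hyperbolic-parabolic type with applications to the discrete Boltzmann equation}, Hokkaido Math. J. 14 (1985).

\bibitem[STW03]{STW03} T.~C.~Sideris, B.~Thomases, and D.~Wang, \emph{Long time behavior of solutions to the 3D compressible Euler equations with damping}, Comm. Partial Differential Equations 28 (2003).

\bibitem[V\'az07]{Vaz07} J.~L.~V\'azquez, \emph{The Porous Medium Equation: Mathematical Theory}, Oxford University Press, 2007.

\bibitem[WY01]{WY01} W.~Wang and T.~Yang, \emph{The pointwise estimates of solutions for Euler equations with damping in multi-dimensions}, J. Differential Equations 173 (2001).

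\bibitem[Zha01]{Zha01} H.~Zhao, \emph{Convergence to strong nonlinear diffusion waves for solutions of $p$-system with damping}, J. Differential Equations 174 (2001).

\end{thebibliography}

\end{document}
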